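\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shA}{\mathcal{A}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ple}{\preccurlyeq}

\begin{document}

\title{Density of shears on $\CC^*\times\CC^*$}
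\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every holomorphic automorphism of $\CC^*\times\CC^*$ is a
locally uniform limit of compositions of monomial maps and shears
$(x,y)\mapsto(x,ye^{h(x)})$. More generally, the limits of such
compositions are exactly the injective holomorphic self-maps with Runge
image. Both results follow from a uniform approximation theorem for
embeddings of wide products of annuli. The proof uses the three circles
theorem, Schottky's theorem, and a transcendental form of degree
reduction. No isotopy to the identity is required.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Shears}
Let $X=\CC^*\times\CC^*$ with coordinates $x$ and $y$, and let $\Aut(X)$
be the group of holomorphic automorphisms with the compact-open topology.
Two kinds of elements can be written down at once. A matrix
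$A=(a_{ij})\in\GL_2(\ZZ)$ determines a {\em monomial map}
$$\mu_A(x,y)=(x^{a_{11}}y^{a_{12}},\,x^{a_{21}}y^{a_{22}}),$$
and a Laurent polynomial $h\in\CC[x,x^{-1}]$ determines a {\em shear}
$$\sigma_h(x,y)=(x,\,ye^{h(x)}).$$
Let $G\subseteq\Aut(X)$ be the subgroup generated by the monomial maps
and the shears. The group $G$ contains the translations of $X$ and
preserves the Haar form
$$\omega=\frac{dx\wedge dy}{xy}$$
up to sign. How large is $G$ in $\Aut(X)$?

Rosay and Rudin raised a question of this kind for the automorphisms of
$\CC^2$ which fix the coordinate axes \cite[Question 9]{RR}. Anders\'en
\cite[p.~1079]{An2} expected $\Aut(X)$ to be generated by the monomial
maps and the shears $\sigma_h$ with $h\in\shO(\CC^*)$. Lin and Zhou have
recently shown that these generate only a meagre subgroup
\cite[Theorem 1.3]{LZ}. They leave open whether the subgroup is dense,
even among the automorphisms which preserve $\omega$ up to sign
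\cite[Remark 1.5]{LZ}.

\subsection{Density}
For $\CC^n$, the corresponding density theorems are due to Anders\'en
\cite{An1} and Anders\'en--Lempert \cite{AL}. As explained by
Forstneri\v{c} and Rosay \cite{FR}, the argument has two steps. An
automorphism $\Phi$ fixing the origin is joined to a linear map by the
isotopy $t^{-1}\Phi(tz)$, and the isotopy is then approximated by flows of
complete vector fields. Lin and Zhou prove density for the automorphisms
of $\CC^n$ which preserve the Haar form of $(\CC^*)^n$
\cite[Theorems 1.1 and 1.2]{LZ}. On the torus itself, the second step is
available for volume preserving isotopies by work of Varolin \cite{Va}.
The first step is missing, since $X$ has no dilations. Our main result is
that density holds nevertheless.

\begin{theorem}\label{dense}
The subgroup $G$ is dense in $\Aut(X)$.
\end{theorem}

\begin{corollary}\label{components}
The connected components of $\Aut(X)$ are the fibers of the homomorphism
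$\Aut(X)\rightarrow\GL_2(\ZZ)$ given by the action on $\pi_1(X)$.
\end{corollary}

No hypothesis on volume is made in Theorem \ref{dense}. As a by-product,
every automorphism of $X$ preserves $\omega$ up to sign. See
\cite[Section 1.3]{LZ} and \cite{ABFP} for this question.

\subsection{Runge embeddings}
The closure of $G$ among all holomorphic self-maps can also be determined.
An open set $\Omega\subseteq X$ is {\em Runge} if the restrictions of
functions in $\shO(X)$ are dense in $\shO(\Omega)$.

\begin{theorem}\label{limits}
A holomorphic map $\Phi:X\rightarrow X$ is a locally uniform limit of
elements of $G$ if and only if $\Phi$ is injective and $\Phi(X)$ is Runge.
\end{theorem}

Theorem \ref{dense} is the case $\Phi(X)=X$. We deduce Theorem
\ref{limits} from a statement about compact pieces of $X$. Set $x=e^{z_1}$
and $y=e^{z_2}$, so
$$X=\CC^2/(2\pi i\ZZ)^2 .$$
For $r\geq 0$, the {\em tube} of width $r$ is the product of annuli
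$$S_r=\{\,z\in X\ :\ |\Re z_1|\leq r,\ |\Re z_2|\leq r\,\}.$$
A {\em Runge embedding} of $S_r$ is an injective holomorphic map $\Phi$
from a neighborhood of $S_r$ to $X$ for which the compact set $\Phi(S_r)$
is $\shO(X)$-convex.

\begin{theorem}\label{uniform}
There is a constant $r_0$ with the following property. For every
$r\geq r_0$ and every Runge embedding $\Phi$ of $S_r$, there exists
$\Psi\in G$ satisfying
$$\Psi\circ\Phi(z)=z+g(z),\qquad |g|\leq e^{-r/9}\ \text{ on }\ S_{r/8}.$$
\end{theorem}

The bound does not depend upon $\Phi$. By Example \ref{sharp}, the
exponential rate is optimal up to the constant in the exponent.

\subsection{Reduction}
Our model is Jung's theorem \cite{Ju}: a polynomial automorphism of the
plane can be made affine by triangular maps which lower the degree step by
step. For $\Phi=(F_1,F_2)$, the role of the degree is played by the
oscillation $N$ of $\log|F_1|$ on a tube. We will find a real number
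$\alpha$ and a Laurent polynomial $h$ for which
\begin{equation}\label{combination}
\log|F_2|+\alpha\log|F_1|+\Re h(F_1)
\end{equation}
has oscillation of order $\log N$ on a slightly smaller tube, however
large $F_2$ may be.

The construction has two parts. The Runge property and the three circles
theorem provide a function $a(F_1)F_2^k$ of slow growth. By Schottky's
theorem, the Laurent polynomial $a$ has few zeros in the relevant annulus.
After these are divided out, $h$ is obtained from $\frac1k\log a$.

\subsection{Plan of the paper}
Estimates for holomorphic functions on tubes are collected in Section
\ref{tubes}. In Section \ref{runge}, we construct the function
$a(F_1)F_2^k$ and bound the Jacobian of a Runge embedding. The reduction
is carried out in Section \ref{reduction}, where the theorems are proven.
Two examples, and the case of $(\CC^*)^n$ for $n\geq3$ which we do not
settle, are discussed in Section \ref{examples}.

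\section{Functions on tubes}\label{tubes}

\subsection{Conventions}\label{conventions}
Lengths, areas, and volumes on $X$ are measured in the flat metric induced
from $\CC^2$. For $u\in\RR^2$, let $T_u$ be the real torus $\Re z=u$. In
particular, $S_0=T_0$. For a function $P$ holomorphic near $S_r$, let
$$\|P\|_r=\max_{S_r}|P|.$$

A {\em unit} is a holomorphic function without zeros. A unit $F$ near
$S_r$ has the form $\exp(\langle m,z\rangle+g)$ with $m\in\ZZ^2$ and $g$
single-valued. We call $m$ the {\em type} of $F$ and define
$$\osc_r(F)=\max_{S_r}\log|F|-\min_{S_r}\log|F|.$$
The mean of $\log|F|$ over $T_u$ is $\langle m,u\rangle$ plus a constant.
Hence,
\begin{equation}\label{typebound}
\osc_r(F)\geq 2r\,(|m_1|+|m_2|).
\end{equation}

Our estimates pass from a tube to a smaller tube with a polynomial loss.

\begin{definition}
A pair $(s,r)$ of real numbers is {\em admissible} if $10\leq s<r\leq 2s$.
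For an admissible pair, let
$$M=M(s,r)=\frac{r^2}{r-s}\ \geq\ 2r .$$
We write $U\ple V$ if $U\leq M^CV$ for an absolute constant $C$.
\end{definition}

The letter $C$ always denotes an absolute constant which may change from
line to line. We will often cut $[s,r]$ into $\ell\leq5$ equal parts,
$$s=\rho_0<\rho_1<\cdots<\rho_\ell=r.$$
Each pair $(\rho_i,\rho_{i+1})$ is admissible with
$M(\rho_i,\rho_{i+1})\leq5M\leq M^2$. An inequality $\ple$ for such a pair
therefore implies the same inequality for $(s,r)$. Let
$$\delta=1/M.$$
A ball of radius $\delta$ centered in $S_{\rho_i}$ is embedded in $X$ and
contained in $S_{\rho_{i+1}}$. The interior estimates for harmonic
functions on these balls give
\begin{equation}\label{interior}
\max_{S_{\rho_i}}|w|\ple\int_{S_{\rho_{i+1}}}|w|,\qquad\quad
\max_{S_{\rho_i}}\Big|\frac{dF}{F}\Big|\ple\osc_{\rho_{i+1}}(F)
\end{equation}
for every harmonic function $w$ and every unit $F$ near $S_{\rho_{i+1}}$.

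\subsection{Convexity}
A plurisubharmonic function which depends only upon the real parts of the
variables is convex. We use two classical consequences, the first of which
is Hadamard's three circles theorem in several variables.

\begin{lemma}\label{convex}
Let $Q(z,t)$ be holomorphic near $S_r\times\CC$, and let $P$ be
holomorphic near $S_r$. Assume neither vanishes identically.
\begin{enumerate}
\item[(i)] The function
$\log\max\{|Q(z,t)|:z\in S_\rho,\ |t|\leq e^\lambda\}$ is convex in
$(\rho,\lambda)\in[0,r]\times\RR$. In particular, $\log\|P\|_\rho$ is
convex in $\rho$.
\item[(ii)] The mean of $\log|P|$ over $T_u$ is convex in $u\in[-r,r]^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Maxima and means over the orbits of a compact torus preserve
plurisubharmonicity. We obtain (ii), and also the convexity in
$(u,\lambda)$ of the maximum of $\log|Q|$ over
$T_u\times\{|t|=e^\lambda\}$. The maximum in (i) is therefore attained
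over one of the four corners $u=(\pm\rho,\pm\rho)$. Each corner gives a
convex function of $(\rho,\lambda)$.
\end{proof}

\begin{lemma}\label{means}
Let $(s,r)$ be admissible. Let $P$ be holomorphic near $S_r$ with
$$\|P\|_r\leq e^\Lambda,\qquad\|P\|_0\geq e^{-\Lambda}$$
for some $\Lambda\geq0$. Then,
\begin{enumerate}
\item[(i)] $\int_{S_r}\big|\log|P|\big|\ple\Lambda$,
\item[(ii)] $\int_{S_s}|dP/P|\ple\Lambda$,
\item[(iii)] the zero divisor of $P$ has area $\ple\Lambda$ in $S_s$,
counted with multiplicities.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $v=\log|P|-\Lambda$ is nonpositive on $S_r$, and
$v(z^0)\geq-2\Lambda$ at some $z^0\in S_0$. In $\CC^2$, the bidisc of
radius $4$ about $z^0$ has volume $(16\pi)^2$. It contains a fundamental
domain for $S_1$, of volume $16\pi^2$. By the sub-mean value inequality,
the mean of $v$ over $S_1$ is at least $-32\Lambda$.

Let $R(u)\leq0$ be the mean of $v$ over $T_u$. We have
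$R(u^0)\geq-32\Lambda$ for some $u^0\in[-1,1]^2$. If $u\in[-r,r]^2$, then
$u'=\frac12(3u^0-u)$ also lies in $[-r,r]^2$. By Lemma \ref{convex},
$$-32\Lambda\leq R(u^0)\leq\tfrac13R(u)+\tfrac23R(u')\leq\tfrac13R(u).$$
Integration over $u$ proves (i).

If $w$ is subharmonic on a ball of radius $\delta$ in $\RR^4$, then on the
concentric ball of half the radius,
$$\int\Delta w\leq C\delta^{-2}\|w\|_{L^1},\qquad
\int|\nabla w|\leq C\delta^{-1}\|w\|_{L^1},$$
where the norms are taken on the full ball. The first bound is obtained
with a cutoff function, and the second then follows from the Riesz
decomposition. We cover $S_s$ by at most $M^C$ such half balls with
centers in $S_s$ and take $w=\log|P|$. Claims (ii) and (iii) follow from
(i) and the Poincar\'e--Lelong formula.
\end{proof}

\subsection{Level curves}
A unit with large oscillation has large level curves. To prove this, we
use Schottky's theorem in the form given by Ahlfors \cite{Ah}: if
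$\varphi$ is holomorphic on the unit disc and omits $0$ and $1$, then
\begin{equation}\label{schottky}
\log|\varphi(\zeta)|\leq\frac{1+|\zeta|}{1-|\zeta|}\,
\big(7+\log^+|\varphi(0)|\big).
\end{equation}
The extraction of a root in the following proof is the classical device
for applying Schottky's theorem to functions which take the value $1$ a
limited number of times.

\begin{proposition}\label{level}
Let $(s,r)$ be admissible, and let $F$ be a unit near $S_r$ with
$$N=\osc_s(F)\geq\Big(\frac{r}{r-s}\Big)^{17}.$$
If $c\in\CC^*$ satisfies $\min_{S_s}|F|\leq|c|\leq\max_{S_s}|F|$, then
$$N\ple\Area\big(\{F=c\}\cap S_r\big).$$
\end{proposition}

\begin{proof}
Let $\kappa=r/(r-s)$, so $2\leq\kappa\leq M$, and let $t=\frac12(s+r)$.
Consider the products of squares
$$D_\rho=\{\,z\in\CC^2\ :\ |\Re z_j|\leq\rho,\ |\Im z_j|\leq\rho
\ \text{ for } j=1,2\,\}.$$
The projection $D_s\rightarrow S_s$ is surjective, and the fibers of
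$D_r\rightarrow S_r$ have at most $r^2$ points. Let $f$ be a branch of
$\log(F/c)$ near $D_r$, and let $\nu$ be the number of points of
$2\pi i\ZZ$ in $f(D_t)$. These values give $\nu$ disjoint level curves of
$f$. By Lelong's inequality, each has area at least $\pi\delta^2$ in
$D_r$. Hence,
\begin{equation}\label{nubound}
\nu\ple\Area\big(\{F=c\}\cap S_r\big).
\end{equation}

Let $q=\nu+1$. For some integer $n$, the function $f$ omits the
progression $2\pi i(n+q\ZZ)$ on $D_t$. Therefore,
$$\varphi=\exp\Big(\frac{f-2\pi in}{q}\Big)$$
omits $0$ and $1$ on $D_t$. By the assumption on $c$, we have
$|\varphi(z^0)|=1$ at some $z^0\in D_s$.

The Poincar\'e metric of curvature $-1$ on a plane domain has density at
most $2$ divided by the distance to the boundary. In the open square of
half-side $t$, the Poincar\'e distance from the center to any point of the
concentric square of half-side $s$ is thus at most
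$$\int_0^1\frac{2\sqrt2\,s\,d\lambda}{t-\lambda s}
=2\sqrt2\,\log\frac{t}{t-s}\leq3\log(2\kappa).$$
Working in each factor, we find for every $z\in D_s$ a holomorphic map
$\gamma$ from the unit disc to $D_t$ with
$$\gamma(0)=z^0,\qquad\gamma(\zeta)=z,\qquad
\frac{1+|\zeta|}{1-|\zeta|}=(2\kappa)^6.$$
Applied to $\varphi\circ\gamma$ and to its reciprocal, inequality
\eqref{schottky} yields $|\Re f(z)|\leq7q(2\kappa)^6$. We conclude
$$N\leq14q(2\kappa)^6\leq\tfrac12\,q\,\kappa^{17}.$$
Since $N\geq\kappa^{17}$, we must have $q\geq2$. Then
$\nu\geq q/2\geq N\kappa^{-17}$, and \eqref{nubound} completes the proof.
\end{proof}

\subsection{A growth lemma}
The following standard absorption argument, a relative of Borel's growth
lemma, will be used twice.

\begin{lemma}\label{growth}
Let $(s,r)$ be admissible, let $p>0$, and let
$H:[s,r]\rightarrow[0,\infty)$ be bounded. Suppose
$$H(s')\leq M(s',r')^p\,H(r')^{3/4}$$
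whenever $s\leq s'<r'\leq r$. Then, $H(s)\leq(16M(s,r))^{4p}$.
\end{lemma}

\begin{proof}
Let $K<\infty$ be the supremum of $(r-s')^{4p}H(s')$ over $s'\in[s,r)$.
For $r'=\frac12(s'+r)$, the hypothesis gives
$$H(s')\leq\Big(\frac{2r^2}{r-s'}\Big)^p\,K^{3/4}\,
\Big(\frac{2}{r-s'}\Big)^{3p}.$$
Hence $K\leq(16r^2)^pK^{3/4}$, and so $K\leq(16r^2)^{4p}$.
\end{proof}

\section{Runge embeddings}\label{runge}

\subsection{First properties}
Let $\Phi=(F_1,F_2)$ be a Runge embedding of $S_r$. We write
$f_j=\log F_j$, so the forms $df_j$ are single-valued. Let $A$ be the
integer matrix whose rows are the types of $F_1$ and $F_2$. In logarithmic
coordinates,
$$\Phi(z)=Az+g(z)$$
with $g$ single-valued. The {\em Jacobian} $J$ is defined by
$$df_1\wedge df_2=J\,\omega,\qquad\omega=dz_1\wedge dz_2 .$$
Since $\Phi$ is injective, $J$ is a unit. We use the notation $\mu_A$ for
the map $z\mapsto Az$ of $X$ even if $A$ is not invertible.

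By the Oka--Weil theorem \cite[Section 5.2]{Ho}, every function
holomorphic near $\Phi(S_r)$ is a uniform limit on $\Phi(S_r)$ of
functions in $\shO(X)$, and hence of Laurent polynomials. The proof of
(ii) below follows an argument of Serre \cite{Se}.

\begin{lemma}\label{basic}
Let $\Phi$ be a Runge embedding of $S_r$.
\begin{enumerate}
\item[(i)] If $\Psi\in G$ and $\rho\leq r$, then $\Psi\circ\Phi$ is a
Runge embedding of $S_\rho$.
\item[(ii)] We have $\det A\neq0$ and $\|J\|_0\geq1$.
\item[(iii)] We have $\osc_\rho(F_1)\geq2\rho$ for all $\rho\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hull of $\Phi(S_\rho)$ lies in $\Phi(S_r)$. Every point of
$\Phi(S_r\setminus S_\rho)$ is separated from $\Phi(S_\rho)$ by one of the
functions $e^{\pm z_j}\circ\Phi^{-1}$, and hence by a Laurent polynomial.
Since automorphisms preserve $\shO(X)$-convexity, (i) follows.

For $P\in\shO(X)$, the form $P\omega$ is closed. Since $\Phi$ is homotopic
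to $\mu_A$,
$$\int_{S_0}(P\circ\Phi)\,J\,\omega
=\det A\cdot\int_{S_0}(P\circ\mu_A)\,\omega.$$
We may choose $P$ with $|(P\circ\Phi)J-1|<\frac12$ on $S_0$. The left side
is then nonzero, so $\det A\neq0$. The choice $P=1$ shows that the mean of
$J$ over $S_0$ is the integer $\det A$. We have proven (ii). The type of
$F_1$ is therefore nonzero, and (iii) follows from \eqref{typebound}.
\end{proof}

\subsection{Eigenfunctions of slow growth}
Consider the flow
$$\tau_t(x,y)=(x,e^ty),\qquad t\in\CC,$$
on the target. The Laurent polynomials of weight $k$ for the flow are the
functions $a(x)y^k$. The following result is the heart of the paper. No
bound on $F_2$ is assumed.

\begin{proposition}\label{slow}
Let $(s,r)$ be admissible, and let $\Phi=(F_1,F_2)$ be a Runge embedding
of $S_r$. Let $L\geq1$ satisfy
$$\osc_r(F_1)\leq e^L,\qquad\min_{S_r}|J|\geq e^{-L}.$$
Then, there exist an integer $k\neq0$ and $a\in\CC[x,x^{-1}]$ for which
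the function $E=a(F_1)F_2^k$ satisfies
$$\|E\|_s=1,\qquad-\log\|E\|_0\ple|k|L.$$
\end{proposition}

\begin{proof}
Cut $[s,r]$ into three equal parts, and let $B=r+5$.

\vspace{6pt}
\noindent{\em Step 1. Short times.}
The pull-back by $\Phi$ of the generator $y\partial_y$ of the flow is
$$\xi=\frac1J\Big(\frac{\partial f_1}{\partial z_1}
\frac{\partial}{\partial z_2}-\frac{\partial f_1}{\partial z_2}
\frac{\partial}{\partial z_1}\Big),$$
since $df_1(\xi)=0$ and $df_2(\xi)=1$. By \eqref{interior}, we have
$|\xi|\leq M^Ce^{2L}$ on $S_{\rho_2}$. Let $\eta=\delta M^{-C}e^{-2L}$.
Then,
$$0<\eta<1,\qquad\log(1/\eta)\ple L.$$
An integral curve of $\xi$ starting in $S_{\rho_1}$ remains in
$S_{\rho_2}$ for all complex times $|t|\leq\eta$. Hence,
\begin{equation}\label{short}
\tau_t\big(\Phi(S_{\rho_1})\big)\subseteq\Phi(S_r)\qquad
\text{for }|t|\leq\eta.
\end{equation}

\vspace{6pt}
\noindent{\em Step 2. Long times.}
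Fix $z^0\in S_0$. We claim
\begin{equation}\label{long}
\tau_{t_0}(\Phi(z^0))\notin\Phi(S_r)\qquad\text{for some }|t_0|\leq B.
\end{equation}
Otherwise, since $B>r+1+\pi$, the formula
$\gamma(t)=\Phi^{-1}(\tau_t(\Phi(z^0)))$ defines a holomorphic map
$$\gamma:\{\,|\Re t|\leq r+1\,\}/2\pi i\ZZ\ \longrightarrow\ S_r.$$
The loop $\Re t=0$ is not contractible in $S_r$, because its image under
$\Phi$ is not contractible in $X$. So one of the functions
$e^{z_j}\circ\gamma$ has winding number $n\neq0$. The mean of
$\Re z_j\circ\gamma$ over the circle $\Re t=\lambda$ is affine in
$\lambda$ with slope $n$, and thus varies by at least $2r+2$. This is
impossible in $S_r$.

\vspace{6pt}
\noindent{\em Step 3. Interpolation.}
By \eqref{long} and the $\shO(X)$-convexity of $\Phi(S_r)$, there is a
Laurent polynomial $P=\sum_ka_k(x)y^k$ with
$$|P|\leq1\ \text{ on }\Phi(S_r),\qquad|P(\tau_{t_0}(\Phi(z^0)))|\geq3.$$
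Let $E_k=a_k(F_1)F_2^k$, and define
\begin{equation}\label{Qdef}
Q(z,t)=P(\tau_t(\Phi(z)))-P(\Phi(z))=\sum_{k\neq0}(e^{kt}-1)E_k(z).
\end{equation}
Let $W(\rho,b)$ be the maximum of $|Q|$ over $z\in S_\rho$ and
$|t|\leq b$. By \eqref{short} and the choice of $P$,
$$W(\rho_1,\eta)\leq2\leq W(s,B).$$
Set
$$\theta=\frac{\log(B/\pi)}{\log(B/\eta)}\in(0,1),\qquad
\rho=s+\theta(\rho_1-s).$$
Since $\log(B/\pi)\geq1$, we have $1/\theta\ple L$. The point
$(\rho,\log\pi)$ lies on the segment from $(s,\log B)$ to
$(\rho_1,\log\eta)$. By Lemma \ref{convex},
$$W(\rho,\pi)\leq W(s,B).$$
For $k\neq0$, the value $E_k(z)$ is the $k$th Fourier coefficient of
$\lambda\mapsto Q(z,i\lambda)$ on $[-\pi,\pi]$. Therefore,
\begin{equation}\label{upper}
\|E_k\|_\rho\leq W(s,B)\qquad\text{for all }k\neq0.
\end{equation}

\vspace{6pt}
\noindent{\em Step 4. Choice of the weight.}
There exists $k\neq0$ with
\begin{equation}\label{lower}
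\|E_k\|_s\geq e^{-|k|(B+2)}\,W(s,B).
\end{equation}
If not, the expansion \eqref{Qdef} would give
$$W(s,B)\leq\sum_{k\neq0}2e^{|k|B}\|E_k\|_s
\leq W(s,B)\sum_{k\neq0}2e^{-2|k|}=\frac{4}{e^2-1}\,W(s,B),$$
which is false. Fix such a $k$. By \eqref{upper} and \eqref{lower}, the
convex function $\rho'\mapsto\log\|E_k\|_{\rho'}$ increases by at most
$|k|(B+2)$ on $[s,\rho]$. Comparing slopes, we find
$$\log\|E_k\|_s-\log\|E_k\|_0\leq
\frac{s\,|k|(B+2)}{\theta(\rho_1-s)}\ple|k|L.$$
We take $E=E_k/\|E_k\|_s$.
\end{proof}

\subsection{The Jacobian}
The hypothesis on $J$ in Proposition \ref{slow} can be removed with the
help of Proposition \ref{slow} itself.

\begin{proposition}\label{jacobian}
Let $(s,r)$ be admissible, let $\Phi=(F_1,F_2)$ be a Runge embedding of
$S_r$, and let $N=\osc_r(F_1)$. Then,
$$\max_{S_s}\big|\log|J|\big|\ple\log N.$$
\end{proposition}

\begin{proof}
By Lemma \ref{basic}, $N\geq20$. For $\rho\in[s,r]$, let
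$$L(\rho)=\log N+\max_{S_\rho}\big|\log|J|\big|.$$
Let $s\leq s'<r'\leq r$. In the next paragraph, the symbol $\ple$ refers
to the pair $(s',r')$, and $[s',r']$ is cut into four equal parts.

Let $E=a(F_1)F_2^k$ be given by Proposition \ref{slow} for the pair
$(\rho_3,\rho_4)$ with $L=L(r')$. By Lemma \ref{means}(ii),
$$\int_{S_{\rho_2}}|dE/E|\ple|k|\,L(r').$$
Away from the zeros of $E$, we have
$$df_1\wedge\frac{dE}{E}=k\,df_1\wedge df_2=kJ\,\omega.$$
Since $|df_1|\ple N$ on $S_{\rho_2}$, we obtain from \eqref{interior}
$$\|J\|_{\rho_1}\ple\int_{S_{\rho_2}}|J|\ple N\,L(r').$$
Also $\|J\|_0\geq1$, and $\log|J|$ is harmonic. Lemma \ref{means}(i) and
\eqref{interior} for the pair $(\rho_0,\rho_1)$ now yield
$$L(s')\ple\log N+\log L(r').$$

Let $H(\rho)=L(\rho)/\log N\geq1$. Then,
$$\log N+\log L(r')\leq2\log N+\log H(r')\leq4H(r')^{3/4}\log N.$$
So $H$ satisfies the hypothesis of Lemma \ref{growth} with an absolute
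exponent $p$, and the result follows.
\end{proof}

\section{Reduction by shears}\label{reduction}

\subsection{Construction of a shear}
We can now find the combination \eqref{combination}.

\begin{proposition}\label{shear}
Let $(s,r)$ be admissible, let $\Phi=(F_1,F_2)$ be a Runge embedding of
$S_r$, and let $N=\osc_r(F_1)$. Assume
\begin{equation}\label{threshold}
\osc_s(F_1)\geq\Big(\frac{r}{r-s}\Big)^{68}.
\end{equation}
Then, there exist $\alpha\in\RR$ and $h\in\CC[x,x^{-1}]$ with
$$\max_{S_s}\Big|\log|F_2|+\alpha\log|F_1|+\Re h(F_1)\Big|\ple\log N.$$
\end{proposition}

\begin{proof}
Cut $[s,r]$ into five equal parts. Apply Proposition \ref{jacobian} to
$(\rho_4,\rho_5)$ and then Proposition \ref{slow} to $(\rho_3,\rho_4)$. We
obtain $E=a(F_1)F_2^k$ with $k\neq0$ and
$$\|E\|_{\rho_3}=1,\qquad-\log\|E\|_0\ple|k|\log N.$$
By Lemma \ref{means} for $(\rho_2,\rho_3)$,
\begin{equation}\label{Ebound}
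\int_{S_{\rho_3}}\big|\log|E|\big|\ple|k|\log N,
\end{equation}
and the zero divisor of $E$ has area $\ple|k|\log N$ in $S_{\rho_2}$.

Let $N_1=\osc_{\rho_1}(F_1)$, and consider the closed annulus
$$\shA=\Big\{\,x\in\CC^*\ :\
\min_{S_{\rho_1}}|F_1|\leq|x|\leq\max_{S_{\rho_1}}|F_1|\,\Big\}.$$
Let $c_1,\ldots,c_d$ be the zeros of $a$ in $\shA$, repeated according to
multiplicity. Since $r/(r-s)\geq2$,
$$\frac{\rho_2}{\rho_2-\rho_1}\leq\frac{5r}{r-s}
\leq\Big(\frac{r}{r-s}\Big)^4.$$
By \eqref{threshold}, Proposition \ref{level} applies to $F_1$, the pair
$(\rho_1,\rho_2)$, and each $c_i$. The zero divisor of $E$ contains the
sum of the divisors $\{F_1=c_i\}$. Comparing areas in $S_{\rho_2}$, we
find
\begin{equation}\label{fewzeros}
d\,N_1\ple|k|\log N.
\end{equation}

Let $P_i=1-F_1/c_i$. Since $c_i\in\shA$, we have
$\|P_i\|_{\rho_1}\leq1+e^{N_1}\leq e^{2N_1}$. The type of $F_1$ is
nonzero, so $F_1/c_i$ takes a negative real value on $S_0$. Hence,
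$\|P_i\|_0\geq1$. By Lemma \ref{means}(i) and \eqref{fewzeros},
\begin{equation}\label{Pbound}
\sum_{i=1}^d\int_{S_{\rho_1}}\big|\log|P_i|\big|\ple d\,N_1\ple|k|\log N.
\end{equation}

Near $\shA$, we can write
$$a(x)=x^j\,e^{kh_0(x)}\prod_{i=1}^d\Big(1-\frac{x}{c_i}\Big)$$
with $j\in\ZZ$ and $h_0$ holomorphic. Let $\alpha=j/k$. The function
$$w=\log|F_2|+\alpha\log|F_1|+\Re h_0(F_1)$$
is harmonic near $S_{\rho_1}$ and satisfies
$$kw=\log|E|-\sum_{i=1}^d\log|P_i|$$
almost everywhere. By \eqref{Ebound}, \eqref{Pbound}, and
\eqref{interior},
$$\max_{S_s}|w|\ple\int_{S_{\rho_1}}|w|\ple\log N.$$
Finally, let $h$ be a partial sum of the Laurent series of $h_0$ with
$|h-h_0|\leq1$ on $\shA$.
\end{proof}

In the situation of Proposition \ref{shear}, write
$\sigma_h\circ\Phi=(F_1,F_2')$. For all integers $m$ and $n$,
$$\log|F_1^m(F_2')^n|
=n\big(\log|F_2'|+\alpha\log|F_1|\big)+(m-n\alpha)\log|F_1|,$$
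and therefore
\begin{equation}\label{monomial}
\osc_s\big(F_1^m(F_2')^n\big)\ple|n|\log N+|m-n\alpha|\,N.
\end{equation}

\subsection{Polynomial bounds}
The number $\alpha$ need not be close to an integer. The monomial maps are
used to take advantage of rational approximations to $\alpha$.

\begin{proposition}\label{polynomial}
Let $r\geq2^{69}$, and let $\Phi$ be a Runge embedding of $S_r$. There
exists $\Psi\in G$ for which both components of $\Psi\circ\Phi=(F_1,F_2)$
satisfy
$$\osc_{r/4}(F_j)\leq r^C.$$
\end{proposition}

\begin{proof}
For $\rho\in[r/2,r]$, define
$$H(\rho)=\inf_{\Psi\in G}\ \osc_\rho(x\circ\Psi\circ\Phi).$$
The function $H$ is bounded, and $H(\rho)\geq2\rho$ by Lemma \ref{basic}.
We claim
\begin{equation}\label{step}
H(s')\ple H(r')^{3/4}\qquad\text{for }\ r/2\leq s'<r'\leq r,
\end{equation}
where $\ple$ refers to the pair $(s',r')$.

Choose $\Psi\in G$ for which $\Psi\circ\Phi=(F_1,F_2)$ satisfies
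$$N=\osc_{r'}(F_1)\leq2H(r').$$
If \eqref{threshold} fails for $(s',r')$, then $H(s')\leq M(s',r')^{68}$
and \eqref{step} holds. Otherwise, let $\alpha$ and $h$ be given by
Proposition \ref{shear}. By Dirichlet's approximation theorem, there are
coprime integers $m$ and $n$ with
$$1\leq n\leq N^{1/2},\qquad|m-n\alpha|\leq N^{-1/2}.$$
The vector $(m,n)$ is the first row of a matrix $A'\in\GL_2(\ZZ)$, and
$F_1^m(F_2')^n$ is the first component of
$\mu_{A'}\circ\sigma_h\circ\Psi\circ\Phi$. By \eqref{monomial},
$$H(s')\ple N^{1/2}\log N\ple H(r')^{3/4}.$$
The claim is proven.

Since $M(r/2,r)=2r$, Lemma \ref{growth} yields $H(r/2)\leq r^C$. After
composing $\Phi$ with an element of $G$, we may therefore assume
$\Phi=(F_1,F_2)$ with
$$\osc_{r/2}(F_1)\leq r^C.$$
Condition \eqref{threshold} holds for the pair $(r/4,r/2)$, because
$\osc_{r/4}(F_1)\geq r/2\geq2^{68}$. We apply Proposition \ref{shear} once
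more, and use \eqref{monomial} with $n=1$ and $m$ an integer nearest to
$\alpha$. Both components of
$$(F_1,\ F_1^mF_2')$$
then have oscillation at most $r^C$ on $S_{r/4}$. This map is obtained
from $\Phi$ by composing with a shear and a monomial map.
\end{proof}

\subsection{Proof of Theorem \ref{uniform}}
We first record a consequence of Brouwer's theorem. Let
$\Theta(z)=z+g(z)$ with $g$ continuous and $|g|\leq\epsilon\leq1$ on
$S_\rho$. For $z'\in S_{\rho-1}$, the map $z\mapsto z'-g(z)$ sends the
closed ball of radius $\epsilon$ about $z'$ to itself. Hence,
\begin{equation}\label{brouwer}
\text{every }z'\in S_{\rho-1}\text{ equals }\Theta(z)\text{ for some }
z\in S_\rho\text{ with }|z-z'|\leq\epsilon.
\end{equation}

Let $\Psi$ be given by Proposition \ref{polynomial}, and write
$$\Psi\circ\Phi(z)=Az+g(z),\qquad
g(z)=\sum_{n\in\ZZ^2}g_n\,e^{\langle n,z\rangle}.$$
After composing with a translation, we may assume $g_0=0$. By
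\eqref{typebound}, the entries of $A$ are bounded by $r^C$. By
\eqref{interior} for the pair $(r/4-1,r/4)$, the first derivatives of $g$
are then bounded by $r^C$ on $S_{r/4-1}$. The Cauchy estimates on the tori
over the four corners give
$$|g_n|\leq r^C\,e^{-(r/4-1)(|n_1|+|n_2|)}\qquad\text{for }n\neq0.$$
Summing the series, we obtain $|g|\leq r^Ce^{-r/8}$ on $S_{r/8}$.

By Lemma \ref{basic}, $\det A$ is a nonzero integer. So the entries of
$A^{-1}$ are also bounded by $r^C$. The map
$$\Theta:S_{r/8}\rightarrow X,\qquad\Theta(z)=z+A^{-1}g(z)$$
satisfies
$$\Psi\circ\Phi=\mu_A\circ\Theta,\qquad
|A^{-1}g|\leq r^Ce^{-r/8}\leq e^{-r/9},$$
provided $r$ exceeds an absolute constant $r_0$. By \eqref{brouwer}, the
image of $\Theta$ contains $S_0$. Since $\Psi\circ\Phi$ is injective,
$\mu_A$ is injective on $S_0$. But $\mu_A$ restricts to a covering of
$S_0$ of degree $|\det A|$. We conclude $A\in\GL_2(\ZZ)$. The element
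$\mu_A^{-1}\circ\Psi\in G$ has the required property. \qed

\subsection{Proof of Theorems \ref{dense} and \ref{limits}}
Let $\Phi:X\rightarrow X$ be injective and holomorphic with Runge image
$\Omega$. Both $\Omega$ and $X$ are pseudoconvex domains in $\CC^2$. For
such a Runge pair, the $\shO(X)$-hull of a compact subset of $\Omega$
equals its $\shO(\Omega)$-hull \cite[Theorem 4.3.3]{Ho}. Since $S_r$ is
$\shO(X)$-convex, $\Phi$ is a Runge embedding of $S_r$ for every $r$.

For $r\geq r_0$, let $\Psi_r\in G$ be given by Theorem \ref{uniform}. By
\eqref{brouwer}, for every $z'\in S_{r/8-1}$ there is a point $z$ with
$$\Psi_r^{-1}(z')=\Phi(z),\qquad|z-z'|\leq e^{-r/9}.$$
Since $\Phi$ is uniformly continuous on compact sets, $\Psi_r^{-1}$
converges to $\Phi$ locally uniformly as $r\rightarrow\infty$. In
particular, Theorem \ref{dense} is proven.

The converse is standard. Suppose a sequence $\Psi_n\in G$ converges
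locally uniformly to $\Phi:X\rightarrow X$. Then $\Phi^*\omega=\pm\omega$,
so $\Phi$ is a local biholomorphism. A locally biholomorphic limit of
injective maps is injective, and $\Psi_n^{-1}\rightarrow\Phi^{-1}$ locally
uniformly on $\Omega=\Phi(X)$. For $P\in\shO(\Omega)$, the functions
$$P\circ\Phi\circ\Psi_n^{-1}\in\shO(X)$$
therefore converge to $P$ locally uniformly on $\Omega$. Hence, $\Omega$
is Runge. \qed

\subsection{Proof of Corollary \ref{components}}
The homomorphism $\Aut(X)\rightarrow\GL_2(\ZZ)$ is locally constant and is
split by the monomial maps. We must show that the kernel is connected. Let
$G_1\subseteq G$ be generated by the conjugates of the shears by monomial
maps. Then $G=G_1\rtimes\GL_2(\ZZ)$, and $G_1$ is the intersection of $G$
with the kernel. By Theorem \ref{dense}, $G_1$ is dense in the kernel. The
paths $t\mapsto\sigma_{th}$ show that $G_1$ is connected. Hence, so is its
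closure. \qed

\section{Examples and questions}\label{examples}

\subsection{Examples}
The first example shows the scales which occur in the reduction.

\begin{example}
Let $\Phi=(F_1,F_2)\in G$ be given by
$$F_1=ye^{x},\qquad F_2=xe^{F_1}.$$
Here $N=\osc_r(F_1)=2e^r+2r$, while $\osc_r(F_2)$ is doubly exponential in
$r$. The function $e^{-F_1}F_2=x$ has slow growth. It is a limit of
functions $a(F_1)F_2$, where $a$ is a Taylor polynomial of $e^{-x}$. In
Proposition \ref{shear}, we may take $\alpha=0$ and $h=-x$. The
combination \eqref{combination} is then $\Re z_1$, with oscillation $2r$
on $S_r$. This is comparable to $\log N$.
\end{example}

The error term in Theorem \ref{uniform} cannot be removed.

\begin{example}\label{sharp}
Let $\epsilon=\frac14e^{-r}$, and let
$$\Phi(x,y)=(x+\epsilon x^2,\ y).$$
The first component is univalent on the disc $|x|<2e^r$ and fixes $0$. The
image of the annulus $e^{-r}\leq|x|\leq e^r$ is bounded by two Jordan
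curves around $0$, and so is $\shO(\CC^*)$-convex. Hence, $\Phi$ is a
Runge embedding of $S_r$. The Jacobian
$$J=\frac{1+2\epsilon x}{1+\epsilon x}$$
satisfies $|J\pm1|\geq\epsilon/2$ on $S_0$. For every $\Psi\in G$, the
Jacobian of $\Psi\circ\Phi$ is $\pm J$. If $\Psi\circ\Phi(z)=z+g(z)$ and
$r\geq8$, the Cauchy estimates force
$$\max_{S_{r/8}}|g|\geq C^{-1}e^{-r}.$$
\end{example}

\subsection{Further questions}
The density question of \cite{LZ} is posed for $(\CC^*)^n$ in every
dimension, and we have answered it only for $n=2$. For $n\geq3$, the
coefficient $a$ of Proposition \ref{slow} would be a Laurent polynomial in
$n-1$ variables. Its zero set is no longer a union of translates of
subtori, and we know of no substitute for Proposition \ref{level}.

Corollary \ref{components} concerns connectedness. We have not shown that
every automorphism of $X$ acting trivially on $\pi_1(X)$ is joined to the
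identity by a {\em path} in $\Aut(X)$. A version of Theorem \ref{uniform}
with parameters would be a natural way to approach this question and, more
generally, the homotopy type of $\Aut(X)$.

\begin{thebibliography}{99}

\bibitem{Ah} L.~V. Ahlfors, {\em An extension of Schwarz's lemma},
Trans. Amer. Math. Soc. {\bf 43} (1938), 359--364.

\bibitem{An1} E. Anders\'en, {\em Volume-preserving automorphisms of
$\CC^n$}, Complex Variables Theory Appl. {\bf 14} (1990), 223--235.

\bibitem{An2} E. Anders\'en, {\em Complete vector fields on $(\CC^*)^n$},
Proc. Amer. Math. Soc. {\bf 128} (2000), 1079--1085.

\bibitem{AL} E. Anders\'en and L. Lempert, {\em On the group of
holomorphic automorphisms of $\CC^n$}, Invent. Math. {\bf 110} (1992),
371--388.

\bibitem{ABFP} L. Arosio, A.~M. Benini, J.~E. Forn{\ae}ss, and H. Peters,
{\em A holomorphic automorphism of $\CC^2$ with a dense proper basin of
attraction}, arXiv:2612.23423.

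\bibitem{FR} F. Forstneri\v{c} and J.-P. Rosay, {\em Approximation of
biholomorphic mappings by automorphisms of $\CC^n$}, Invent. Math.
{\bf 112} (1993), 323--349; erratum, {\bf 118} (1994), 573--574.

\bibitem{Ho} L. H\"ormander, {\em An introduction to complex analysis in
several variables}, third edition, North-Holland, Amsterdam, 1990.

\bibitem{Ju} H.~W.~E. Jung, {\em \"Uber ganze birationale Transformationen
der Ebene}, J. Reine Angew. Math. {\bf 184} (1942), 161--174.

\bibitem{LZ} Z. Lin and X. Zhou, {\em Subgroups generated by simple
holomorphic automorphisms of $(\CC^*)^n$}, arXiv:2612.34141.

\bibitem{RR} J.-P. Rosay and W. Rudin, {\em Holomorphic maps from $\CC^n$
to $\CC^n$}, Trans. Amer. Math. Soc. {\bf 310} (1988), 47--86.

\bibitem{Se} J.-P. Serre, {\em Une propri\'et\'e topologique des domaines
de Runge}, Proc. Amer. Math. Soc. {\bf 6} (1955), 133--134.

\bibitem{Va} D. Varolin, {\em The density property for complex manifolds
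and geometric structures}, J. Geom. Anal. {\bf 11} (2001), 135--160.

\end{thebibliography}

\end{document}
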